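\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label=\textup{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\W}{\mathcal W}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\lo}{\underline x}
\newcommand{\hi}{\overline x}
\newcommand{\T}{\mathsf T}

\title{Trust-region subproblems of integer optimal control in quasi-polynomial
time: arbitrary value sets on minor-free meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Trust-region methods for control problems with total variation regularization
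solve a combinatorial subproblem in every iteration. Beyond one space dimension,
this subproblem has been conjectured to be strongly NP-hard. We solve it exactly
by a deterministic quasi-polynomial algorithm, for every finite set of control
values and on every family of meshes whose adjacency graphs exclude a fixed minor.
This includes all two-dimensional meshes of a fixed surface and covers
vector-valued continuous-or-off controls. The algorithm permits separable convex
costs and polylogarithmically many separable convex constraints. It therefore also
computes global $\varepsilon$-minimizers of discretized control problems with few
observations. On three-dimensional grids, the subproblem is strongly NP-hard.
\end{abstract}

\noindent\textbf{MSC:} 90C10, 49M37, 68Q25, 05C83

\section{Introduction}

The subject of this paper is the problem
\begin{equation}\label{eq:P}\tag{P}
\min_{x\in\W^V}\; J(x):=\sum_{v\in V}\theta_v(x_v)+\sum_{uv\in E}\alpha_{uv}|x_u-x_v|
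\quad\text{such that}\quad
\beta(x):=\sum_{v\in V}\beta_v(x_v)\le b .
\end{equation}
Here, $G=(V,E)$ is a graph with $n$ vertices, typically the adjacency graph of the
cells of a mesh, and $\W\subset\Z$ is a finite set of control values. The weights
$\alpha_{uv}$ are nonnegative, so the second sum is a discrete total variation.
The functions $\theta_v\colon\W\to\Q$ and $\beta_v\colon\W\to\Z^k$ are convex, and
the constraint is understood componentwise. Assumption~\ref{asm:data} gives the details.

Problem \eqref{eq:P} contains the subproblem of the trust-region method for integer
optimal control from \cite{LM,MSc}. There, $\theta_v$ comes from linearizing the
smooth part of the objective, and the constraint is an $L^1$ trust region.
Friedemann and Wachsmuth \cite{FW} extended the method to controls that are either
off or take values in an interval. Their subproblem is again of the form
\eqref{eq:P}, see Section~\ref{sec:2d}. On an interval, these subproblems are solved
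by dynamic programming \cite{FW,MW,SM}.

In higher dimensions, the subproblem is the bottleneck of the method and is passed
to integer programming solvers. Manns and Severitt \cite{MSe} conjectured that it is
strongly NP-hard on two-dimensional grids, even for $\W=\{0,1\}$. Its complexity for
general $\W$ and dimension at least two is listed as open in \cite{BMMS}. The
conjecture is supported in \cite{MSe} by a reduction from minimum bisection in
subgraphs of the grid. Bisection is NP-hard in general graphs \cite{GJS}, and
Papadimitriou and Sideri \cite{PS} conjectured the same for planar graphs. For
graphs with an excluded minor, the best published exact bound that we know of is
$2^{O(\sqrt n)}$, obtained by dynamic programming over separators \cite{AST,JKLS}.
A bicriteria approximation scheme for planar graphs is given in \cite{FKM}.

Our main result, Theorem~\ref{thm:main}, is the following. Fix a graph $H$ and a
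value set $\W$, and let $\omega$ be the total size of the slopes of the functions
$\beta_v$. If $G$ has no minor $H$, then \eqref{eq:P} can be solved exactly in time
\[
\exp\bigl(O\bigl((k\log(n+\omega))^{11}\bigr)\bigr)
\]
times a polynomial in the input length. The costs may be arbitrary rational numbers.
Both conjectures above are therefore false unless all problems in NP have
quasi-polynomial algorithms. Under the same proviso, the result covers every
minor-closed class that it could cover, because the only remaining one is the class
of all graphs. The dependence on $\omega$ is needed as well, since large weights lead
to weak NP-hardness \cite{Fu,SM}. In three dimensions, the subproblem is strongly
NP-hard already on uniform grids (Theorem~\ref{thm:3d}).

The theorem does not reduce to the case of two values and a planar graph. The
standard formulation of \eqref{eq:P} as a cut problem stacks one copy of $G$ for each
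level set, cf.\ \cite{Ho}, and links the copies so that the level sets are nested.
The links cannot be dropped if the values are not equidistant. Two linked copies of
a planar grid already contain arbitrarily large clique minors. Moreover, a graph with
an excluded minor need not have any topological structure to start from: a grid with
one added universal vertex is an example.

The proof has two parts. The first is valid for every graph. It shows that among
polylogarithmically many yes-or-no questions about the level sets of the minimizer,
one combination of answers can always be ruled out. The reason is that this
combination would allow an exchange which keeps feasibility and does not increase
the objective. Pigeonhole exchanges of this kind go back at least to \cite{ES}.
Exchanges between different levels come from the sunflower lemma \cite{ER} and an
averaging argument. The disambiguation technique of Alon, Hanneke, Holzman and Moran
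\cite{AHHM} then answers a whole batch of questions at the price of a
quasi-polynomial branching. The second part shows that $O(\log^2n)$ batches
determine the minimizer on a balanced separator. It uses a decomposition theorem of
Grohe \cite{Gr} and separators made of tree paths, in the spirit of \cite{LT}. Local
extrema of the minimizer are removed in rounds, much as in tree contraction \cite{MR}.

Section~\ref{sec:abstract} states the abstract result on partial labelings, and
Section~\ref{sec:exchange} contains the exchange argument. The algorithm is given
and analyzed in Section~\ref{sec:main}. The consequences for control problems follow
in Section~\ref{sec:control}.

\section{Abstract completion of partial labelings}\label{sec:abstract}

Let $X$ be a set with $N\ge2$ elements and let $m\ge1$. A \emph{partial labeling} is a
map from a subset of $X$ to $\{0,1\}$. Suppose that for each $m$-element set
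$T\subset X$ we are given a \emph{forbidden labeling} $\sigma_T\colon T\to\{0,1\}$.
A partial labeling is \emph{admissible} if it extends none of the $\sigma_T$.

\begin{theorem}\label{thm:complete}
In time $\exp(O(m\log^2N))$ one can compute a list of maps $X\to\{0,1\}$ such that
every admissible partial labeling is extended by a member of the list.
\end{theorem}

This is an algorithmic form of the disambiguation theorem for partial concept classes
from \cite{AHHM}. The proof is their halving argument, and we include it in
Appendix~\ref{sec:appendix}.

\section{Recognizing parts of the minimizer}\label{sec:exchange}

In this section, $G$ is an arbitrary graph.

\subsection{Preliminaries}

Write $\W=\{\nu_0<\dots<\nu_q\}$ with $q\ge1$, and let $\gamma_j:=\nu_j-\nu_{j-1}$.

\begin{assumption}\label{asm:data}
The weights $\alpha_{uv}\ge0$ are rational. For each $v\in V$, the slopes
\[
c_{v,j}:=\frac{\theta_v(\nu_j)-\theta_v(\nu_{j-1})}{\gamma_j}\in\Q,
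\qquad
w_{v,j}:=\frac{\beta_v(\nu_j)-\beta_v(\nu_{j-1})}{\gamma_j}\in\Z^k
\]
are (componentwise) nondecreasing in $j=1,\dots,q$, where $k\ge1$.
\end{assumption}

For $q=1$ the monotonicity is no restriction. A linear equation with integer
coefficients can always be imposed as two inequalities. We set
\[
\omega:=1+\sum_{v,j}\|w_{v,j}\|_\infty,\qquad \Lambda:=k\log_2(n+\omega).
\]
Constants may depend on $\W$ and, later, on $H$. Running times are stated up to a
polynomial factor in the input length. Note that $\beta$, and each of its partial
sums, ranges over a known box with $\exp(O(\Lambda))$ integer points.

For disjoint $C,T\subset V$, let $\alpha(C,T)$ be the total weight of the edges between
them. Put $w_j(C):=\sum_{v\in C}w_{v,j}$ and
$f_j(C):=\sum_{v\in C}c_{v,j}+\alpha(C,V\setminus C)$. Up to additive constants,
\begin{equation}\label{eq:levels}
J(x)=\sum_{j=1}^q\gamma_jf_j(\{x\ge\nu_j\}),\qquad
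\beta(x)=\sum_{j=1}^q\gamma_jw_j(\{x\ge\nu_j\}).
\end{equation}
For disjoint $C,T$ we have
\begin{equation}\label{eq:marginal}
f_j(T\cup C)-f_j(T)=f_j(C)-2\alpha(C,T).
\end{equation}

We may assume that $J$ is injective on $\W^V$. Indeed, let $\delta$ be the reciprocal
of a common denominator of the cost data and add
$\delta\sum_i(2(\nu_q-\nu_0)+2)^{-i}x_{v_i}$ to $J$, where $V=\{v_1,\dots,v_n\}$. This
breaks all ties and preserves strict inequalities and Assumption~\ref{asm:data}.
Whenever \eqref{eq:P} is feasible, $x^*$ denotes its unique minimizer and
$S_j:=\{x^*\ge\nu_j\}$.

A \emph{small instance} arises from \eqref{eq:P} by fixing the variables outside a set
of at most $n/2$ vertices, possibly restricting $\W$ to two consecutive values, and
changing $b$. It is an instance of \eqref{eq:P} on an induced subgraph. It satisfies
Assumption~\ref{asm:data}, its objective is injective, and $\omega$ does not increase.
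Small instances will be solved recursively.

\subsection{The exchange argument}

Fix a level $j\in\{1,\dots,q\}$. A \emph{pair} $(Z,K)$ consists of disjoint subsets of
$V$ with $K\neq\emptyset$. It represents the claim that $K\subset S_j$ if $Z\subset S_j$.

\begin{definition}
A pair $(Z,K)$ is \emph{true} if $Z\subset S_j$, the set $K$ is a component of
$G[S_j\setminus Z]$, and $x^*=\nu_j$ on $K$. It is \emph{false} if $Z\subset S_j$ and
$K\not\subset S_j$. A subset of a family $\C$ of pairs is a \emph{correct verdict} if it
contains all true pairs of $\C$ and no false pair.
\end{definition}

Many pairs are neither true nor false. A correct verdict may treat them arbitrarily.

\begin{theorem}\label{thm:verdict}
Given a nonempty family $\C$ of pairs, one can compute a list of subsets of $\C$ that
contains a correct verdict. The length of the list, the running time and the number of
small instances to be solved are at most $\exp(O(\Lambda^2(\Lambda+\log|\C|)^2))$.
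\end{theorem}

For the proof, let $X$ consist of all points $(Z,K,u,a)$ with $(Z,K)\in\C$, $u\in K$ and
$a=(a_1,\dots,a_j)$, where $a_i\in\{-\omega,\dots,\omega\}^k$. The minimizer defines a
partial labeling $\tau$ of $X$:
\begin{itemize}
\item $\tau(Z,K,u,a)=1$ if $(Z,K)$ is true.
\item $\tau(Z,K,u,a)=0$ if $Z\subset S_j$, $u\notin S_j$, and the component $C$ of $u$ in
$G[K\setminus S_j]$ satisfies $w_j(C\setminus S_i)=a_i$ for all $i=1,\dots,j$.
\end{itemize}
The two cases exclude each other since $u\in K$. We set
\[
r:=\gamma_j+\sum_{i=1}^j\gamma_i,\qquad
s:=\lceil kq\log_2(2\omega+1)\rceil,\qquad m:=2rs^2+1=O(\Lambda^2).
\]

\begin{lemma}[Exchange]\label{lem:exchange}
For any $m$ distinct points of $X$, one can compute a labeling of these points which is
not extended by $\tau$. This takes time $\exp(O(m))$ and $O(m)$ small instances.
\end{lemma}

\begin{proof}
Denote the points by $(Z_t,K_t,u_t,a_t)$, $t=1,\dots,m$, and let $Y:=\bigcup_tZ_t$. We may
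assume that $\tau$ is defined at all of them, since otherwise every output is correct.
Then $Y\subset S_j$. It suffices to find labels on some of the points that $\tau$ cannot
take simultaneously.

\emph{Step 1: Reduction to independent regions.}
If $u_t\in Y$ for some $t$, the label $0$ is impossible at $t$ and we are done. Otherwise,
let $L_t$ be the component of $u_t$ in $G[K_t\setminus Y]$. We observe the following.
\begin{itemize}
\item If $t$ has the label $1$, then $L_t$ is a component of $G[S_j\setminus Y]$ and
$x^*=\nu_j$ on $L_t$.
\item If $t$ has the label $0$, let $C_t$ be the component of $u_t$ in $G[K_t\setminus S_j]$.
It is connected and avoids $Y$, so $C_t\subset L_t$. All neighbors of $C_t$ in
$L_t\setminus C_t$ lie in $S_j$.
\end{itemize}
If $L_t=L_{t'}$ for some $t\ne t'$, the labels $(1,0)$ at $(t,t')$ are impossible, because
they give $u_{t'}\in S_j$ and $u_{t'}\notin S_j$. If $L_t\ne L_{t'}$ intersect or are joined
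by an edge, the labels $(1,1)$ are impossible. We may thus assume that the sets $L_t$ are
pairwise disjoint and nonadjacent. We discard a largest one. The remaining $2rs^2$ sets
have at most $n/2$ vertices each.

For a remaining index $t$ and $z\in\Z^k$, define
\[
\psi_t(z):=\max\bigl\{f_j(C)-2\alpha\bigl(C,(Y\cup L_t)\setminus C\bigr)
\bigm| C\subset L_t,\ w_j(C)\ge z\bigr\}.
\]
By \eqref{eq:marginal}, the maximized term equals
$f_j(Y\cup L_t)-f_j((Y\cup L_t)\setminus C)$. Hence $\psi_t(z)$ is obtained from a small
instance with the values $\nu_{j-1},\nu_j$. We compute $\psi_t(a_{t,i})$ for $i=1,\dots,j$.
If one of these problems is infeasible, or if
$\|a_{t,i}\|_\infty>\sum_{v\in L_t}\|w_{v,j}\|_\infty$ for some $i$, then the label $0$ is
impossible at $t$ and we are done. We assume that this does not happen.

\emph{Step 2: Local moves.}
Suppose that $t$ has the label $1$ and let $i\le j$. The \emph{lowering of type $i$} changes
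$x^*$ from $\nu_j$ to $\nu_{j-1}$ on a maximizer $C$ for $\psi_t(a_{t,i})$. Only the level
set $S_j$ is affected. The neighbors of $C$ in $S_j$ are exactly its neighbors in
$Y\cup L_t$. By \eqref{eq:levels} and \eqref{eq:marginal}, the changes of $J$ and $\beta$ are
\begin{equation}\label{eq:lower}
\Delta J=-\gamma_j\psi_t(a_{t,i}),\qquad \Delta\beta\le-\gamma_ja_{t,i}.
\end{equation}

Suppose that $t$ has the label $0$. The \emph{raising} changes $x^*$ to $\nu_j$ on the
nonempty set $C_t$. For each $i\le j$, it adds $C_{t,i}:=C_t\setminus S_i$ to $S_i$. Every
neighbor of $C_{t,i}$ in $(Y\cup L_t)\setminus C_{t,i}$ lies in $S_i$: it belongs to
$Y\subset S_j$, or to $L_t\setminus C_t$ and hence to $S_j$, or to $C_t\cap S_i$, and we have
$S_j\subset S_i$. Together with $c_{v,i}\le c_{v,j}$ and $w_j(C_{t,i})=a_{t,i}$, this gives
\[
f_i(S_i\cup C_{t,i})-f_i(S_i)
\le f_j(C_{t,i})-2\alpha\bigl(C_{t,i},(Y\cup L_t)\setminus C_{t,i}\bigr)
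\le\psi_t(a_{t,i}).
\]
Since $w_{v,i}\le w_{v,j}$, the raising satisfies
\begin{equation}\label{eq:raise}
\Delta J\le\sum_{i=1}^j\gamma_i\psi_t(a_{t,i}),\qquad
\Delta\beta\le\sum_{i=1}^j\gamma_ia_{t,i}.
\end{equation}
Moves at different indices act on disjoint, nonadjacent sets, so their effects add up.

\emph{Step 3: Balancing.}
For a set $I$ of remaining indices, all entries of $\sum_{t\in I}a_t$ lie in
$[-\omega,\omega]$, because the $L_t$ are disjoint. There are thus at most $2^s$ possible
sums. The number of $s$-element index sets is
\[
\binom{2rs^2}{s}\ge(2rs)^s\ge2^s\,s!\,r^s ,
\]
so at least $s!\,r^s$ of them have the same sum. The sunflower lemma \cite{ER} says that
among more than $s!\,(r-1)^s$ distinct $s$-element sets, there are $r$ whose pairwise
intersections all coincide. Removing this common intersection yields disjoint nonempty
index sets $I_1,\dots,I_r$ with a common sum $(\bar a_1,\dots,\bar a_j)$.

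We assign the role ``raise'' to $\gamma_j$ of these sets and, for each $i\le j$, the role
``lower with type $i$'' to $\gamma_i$ of them. Let $\Psi_i(I):=\sum_{t\in I}\psi_t(a_{t,i})$ and
\[
\Theta:=\sum_{i=1}^j\Bigl(\gamma_i\sum_{I\text{ raises}}\Psi_i(I)
-\gamma_j\sum_{I\text{ lowers with type }i}\Psi_i(I)\Bigr).
\]
If the roles are assigned uniformly at random, each bracket has mean zero. Hence some
assignment has $\Theta\le0$. Index sets and roles with these properties can be found by
trying all $(r+1)^{m-1}$ possibilities.

We claim that $\tau$ cannot be $0$ on all raising sets and $1$ on all lowering sets.
Otherwise, we perform all the assigned moves. By \eqref{eq:lower} and \eqref{eq:raise},
$J$ changes by at most $\Theta\le0$, and $\beta$ changes by at most
\[
\gamma_j\sum_{i=1}^j\gamma_i\bar a_i-\sum_{i=1}^j\gamma_i\gamma_j\bar a_i=0 .
\]
The new point is feasible, and it differs from $x^*$ since at least one raising is
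performed. This contradicts the uniqueness of the minimizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:verdict}]
We have $\log|X|=O(\Lambda+\log|\C|)$. Apply Lemma~\ref{lem:exchange} to all $m$-element
subsets of $X$ and take the outputs as forbidden labelings. Then $\tau$ is admissible,
and Theorem~\ref{thm:complete} provides a list containing an extension of $\tau$. For
each member $h$ of the list, we output the set of pairs $(Z,K)$ with $h(Z,K,u,a)=1$ for
all $u$ and $a$. If $h$ extends $\tau$, this set contains every true pair. For a false
pair, there are $u\in K\setminus S_j$ and $a$ with $\tau(Z,K,u,a)=0$, so the pair is
rejected.
\end{proof}

\section{Solution on graphs with an excluded minor}\label{sec:main}

\begin{theorem}\label{thm:main}
Fix a graph $H$ and a finite set $\W\subset\Z$. There is a deterministic algorithm which,
given an instance of \eqref{eq:P} that satisfies Assumption~\ref{asm:data} and whose graph
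has no minor $H$, computes a minimizer or detects infeasibility in time
$\exp(O(\Lambda^{11}))$ times a polynomial in the input length.
\end{theorem}

Section~\ref{sec:core} identifies a set of vertices whose removal leaves only small
instances. Sections~\ref{sec:bounds} and~\ref{sec:conv} show how to determine $x^*$ on
this set.

\subsection{The core and its separators}\label{sec:core}

For $\lambda\ge1$, we say that a graph is \emph{$\lambda$-flat} if, for all $\varrho\ge1$,
each of its connected minors of radius at most $\varrho$ has treewidth at most
$\lambda\varrho$. The \emph{torso} of a bag in a tree decomposition is the graph induced
by the bag, with the intersections with neighboring bags completed to cliques. We use
the following result.

\begin{theorem}[{Grohe \cite[Section~4]{Gr}}]\label{thm:grohe}
For every $H$ there are $\lambda,\mu\ge1$ such that every graph without a minor $H$ has a
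tree decomposition in which each torso becomes $\lambda$-flat after deleting at most
$\mu$ vertices. Such a decomposition can be computed in polynomial time.
\end{theorem}

The vertices to be deleted can be found by enumeration, because $\lambda$-flatness is
minor-closed and hence decidable in polynomial time \cite{RS}.

\begin{lemma}[Core]\label{lem:core}
Let $G$ have no minor $H$ and let $n>\mu$. In polynomial time, one can find a set $A\subset V$
with $|A|\le\mu$ and a connected $\lambda$-flat graph $\Gamma$ on a nonempty set
$V_\Gamma\subset V\setminus A$ such that
\begin{enumerate}
\item $G[V_\Gamma]$ is a subgraph of $\Gamma$,
\item every component $D$ of $G-(A\cup V_\Gamma)$ has at most $n/2$ vertices, and the
neighbors of $D$ in $V_\Gamma$ form a clique of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the decomposition of Theorem~\ref{thm:grohe}, choose a bag $B$ such that each component
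of $G-B$ has at most $n/2$ vertices. The neighbors of such a component form a clique of the
torso. Let $A$ be the set deleted from the torso. If all components of $G-A$ have at most
$n/2$ vertices, let $\Gamma$ be any single vertex outside $A$.

Otherwise, exactly one component of $G-A$ is larger, and it meets $B$. Vertices of $B$ that
are connected in $G-A$ are also connected in the torso minus $A$. Let $\Gamma$ be the
component of the torso minus $A$ that contains the $B$-vertices of the large component. A
component $D$ of $G-(A\cup V_\Gamma)$ that avoids $B$ is a component of $G-B$. One that
meets $B$ has no neighbor in $V_\Gamma$, so it is one of the small components of $G-A$. In
both cases, (ii) holds.
\end{proof}

We call the components in (ii) \emph{pockets}. Property (ii) has the following consequence:
\begin{equation}\label{eq:shortcut}
\text{if $K\subset V\setminus A$ is connected in $G$, then $K\cap V_\Gamma$ is empty or
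connected in $\Gamma$.}
\end{equation}
The graph $\Gamma$ has no minor $K_{\lambda+2}$. Thus each pocket has at most
$\lambda+\mu+1$ neighbors. By Mader's theorem \cite{Ma}, there is a constant $d\ge1$ such that
every simple minor of $\Gamma$ has at most $d$ times as many edges as vertices. We fix a
spanning tree $\T$ of $\Gamma$ and set
\[
\kappa:=16\,d\,q\,2^q,\qquad \ell:=\lfloor\log_2n\rfloor+1,\qquad p:=\lambda\ell+1+\kappa .
\]
A set $R\subset V_\Gamma$ is \emph{simple} if $\Gamma-R$ has at most $\kappa$ components.
The next lemma shows that every simple set can be separated along the one tree $\T$, which
does not depend on the set.

\begin{lemma}[Separators]\label{lem:sep}
Let $R$ be simple and $U\subset R$. There is a union $\Pi\subset R$ of at most $p$ paths of
$\T$ such that each component of $\Gamma[R\setminus\Pi]$ contains at most $|U|/2$ vertices
of $U$.
\end{lemma}

\begin{proof}
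Contract each component of $\Gamma-R$ to a vertex. The image of $\T$ is connected and
spanning, so it contains a spanning tree $\T'$ of the contracted graph. Root $\T'$ and
partition its vertices into heavy paths \cite{ST}, joining each inner vertex to a child
with the largest subtree. Each path to the root meets at most $\ell$ heavy paths.
Contracting all heavy paths thus gives a minor of $\Gamma$ with radius at most $\ell$ and
treewidth at most $\lambda\ell$.

Weight each vertex of this minor by the number of vertices of $U$ that it contains. Some
bag of an optimal tree decomposition leaves only components of weight at most $|U|/2$. This
bag consists of at most $\lambda\ell+1$ disjoint paths of $\T'$. Deleting from them the at
most $\kappa$ vertices that represent components of $\Gamma-R$ leaves at most $p$ paths of
$\T$, all contained in $R$. Their union is the desired set.
\end{proof}

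\subsection{Improving bounds on the minimizer}\label{sec:bounds}

For each pocket $D$, each choice of values on the neighbors of $D$, and each possible value
of $\sum_{v\in D}\beta_v(x_v)$ taken as the right-hand side, we solve the small instance on
$D$. Let $\mathcal Y_D\subset\W^D$ be the list of the minimizers. It has $\exp(O(\Lambda))$
members. By optimality and injectivity of $J$,
\begin{equation}\label{eq:pocket}
x^*|_D\in\mathcal Y_D .
\end{equation}

The algorithm branches and maintains bounds $\lo,\hi\in\W^V$ on each branch. It first
branches on the values on $A$, and sets $\lo=\hi$ equal to these values on $A$. Elsewhere,
it starts with $\lo=\nu_0$ and $\hi=\nu_q$. The lower bound is improved by the following
procedure.

\medskip\noindent\textbf{Procedure $\operatorname{Lift}(j)$.}
\begin{enumerate}[label=\arabic*.]
\item Let $F:=\{\lo\ge\nu_j\}$ and $Z(\Pi):=F\cup(\Pi\cap\{\hi\ge\nu_j\})$. Let $\mathcal Z$
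consist of the sets $Z(\Pi)$, where $\Pi$ is a possibly empty union of at most $\ell p$ paths
of $\T$. Set $M_{-1}(Z):=\emptyset$ for $Z\in\mathcal Z$.
\item For $i=0,\dots,\ell$, do the following.
\begin{enumerate}[label=(\alph*)]
\item If $i=0$, let $\C_i$ consist of all $(Z,K)$ where $Z\in\mathcal Z$ and $K$ is a component
of $G[\{v\in D\mid y_v\ge\nu_j\}\setminus Z]$ for some pocket $D$ and some $y\in\mathcal Y_D$.

If $i\ge1$, let $\C_i$ consist of all $(Z,K)$ where $Z\in\mathcal Z$ and $K$ is a component of
$G[(Z'\cup M_{i-1}(Z'))\setminus Z]$ for some $Z'\in\mathcal Z$.
\item Branch over the list of verdicts for $\C_i$ from Theorem~\ref{thm:verdict}. If $\C_i$ is
empty, use the empty verdict.
\item Let $M_i(Z)$ be the union of $M_{i-1}(Z)$ and all $K$ with $(Z,K)$ in the chosen verdict.
\end{enumerate}
\item Replace $\lo_v$ by $\max\{\lo_v,\nu_j\}$ for all $v\in M_\ell(F)$.
\end{enumerate}

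An \emph{upward sweep} runs $\operatorname{Lift}(q),\dots,\operatorname{Lift}(1)$ in this
order. A \emph{downward sweep} does the same after the substitution $x\mapsto-x$. This
substitution preserves Assumption~\ref{asm:data} and exchanges the roles of $\lo$ and $\hi$.

From now on, we follow a branch on which the values on $A$ and all verdicts are correct.
Since no false pair is accepted,
\begin{equation}\label{eq:sound}
Z\subset S_j\quad\Longrightarrow\quad M_i(Z)\subset S_j .
\end{equation}
With $Z=F$, this shows that $\lo\le x^*\le\hi$ holds at all times.

Progress is measured by an auxiliary vector that is used only in the analysis. It allows us
to flatten the parts of $x^*$ which are already known.

\begin{definition}
A vector $\hat x\in\W^{V_\Gamma}$ is \emph{compatible} if, for every $v\in V_\Gamma$, the
projection of $\hat x_v$ onto $[\lo_v,\hi_v]$ equals $x^*_v$. A \emph{peak} of $\hat x$ at
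level $j$ is a simple component $R$ of $\Gamma[\{\hat x\ge\nu_j\}]$ with $\hat x=\nu_j$ on $R$.
\end{definition}

A compatible vector remains compatible when the bounds are tightened.

\begin{lemma}[Peaks]\label{lem:peak}
Let $\hat x$ be compatible and let $R$ be a peak of $\hat x$ at level $j$. After an upward
sweep, $\lo\ge\nu_j$ holds on $R\cap S_j$.
\end{lemma}

\begin{proof}
Write $O_i:=\{v\in V\mid\lo_v<\nu_i\le x^*_v\}$ with the current bound $\lo$. These sets can
only shrink. They avoid $A$, and compatibility gives
$O_i\cap V_\Gamma\subset\{\hat x\ge\nu_i\}$. Let $\mathcal D$ be the set of pockets with a
neighbor in $R$. For $D\in\mathcal D$, the neighbors of $D$ in $V_\Gamma$ form a clique that
meets $R$. Consequently,
\begin{equation}\label{eq:nbr}
\text{every neighbor $v\in V_\Gamma$ of $D$ with $\hat x_v\ge\nu_j$ lies in $R$ and has
$\hat x_v=\nu_j$.}
\end{equation}

\emph{Step 1: The higher levels in the pockets.}
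Let $D\in\mathcal D$. We show for $i=q,\dots,j+1$ that $O_i\cap D=\emptyset$ after
$\operatorname{Lift}(i)$. By \eqref{eq:nbr}, no neighbor of $D$ lies in $O_i$. At the start of
$\operatorname{Lift}(i)$ we have $O_i=S_i\setminus F$, so every component $K$ of
$G[S_i\setminus F]$ that meets $D$ is contained in $D$. Moreover, $x^*=\nu_i$ on $K$. This is
clear for $i=q$, and it follows from $O_{i+1}\cap D=\emptyset$ otherwise. Hence $(F,K)$ is
true at level $i$, and it belongs to $\C_0$ by \eqref{eq:pocket}. Thus $K\subset M_0(F)$, and
$K$ is removed from $O_i$.

\emph{Step 2: The level $j$.}
At the start of $\operatorname{Lift}(j)$, put $U:=O_j\cap(R\cup\bigcup_{D\in\mathcal D}D)$. By
Lemma~\ref{lem:core}(i) and \eqref{eq:nbr}, $U$ is a union of components of
$G[S_j\setminus F]$. We have $x^*=\nu_j$ on $U$. In the pockets this follows from Step~1, and
on $R$ it follows from compatibility. Compatibility also gives
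\begin{equation}\label{eq:premise}
Z(\Pi)=F\cup(\Pi\cap S_j)\subset S_j\qquad\text{for all }\Pi\subset R .
\end{equation}
Therefore, for $\Pi\subset R$, every component $K\subset U$ of $G[S_j\setminus Z(\Pi)]$ gives a
true pair $(Z(\Pi),K)$. We prove the following statement by induction on $i=0,\dots,\ell$.
\begin{quote}
Let $\Pi\subset R$ be a union of at most $(\ell-i)p$ paths of $\T$. If $K\subset U$ is a
component of $G[S_j\setminus Z(\Pi)]$ with $|K\cap V_\Gamma|<2^i$, then $K\subset M_i(Z(\Pi))$.
\end{quote}
It suffices to show that $(Z(\Pi),K)\in\C_i$. For $i=0$, the set $K$ lies in one pocket, and we
use \eqref{eq:pocket}.

Let $i\ge1$. Lemma~\ref{lem:sep}, applied to $K\cap V_\Gamma\subset R$, gives a set $\Pi'$. Put
$Z':=Z(\Pi\cup\Pi')$. Each component $K'$ of $G[K\setminus Z']$ is a component of
$G[S_j\setminus Z']$, and it avoids $\Pi'$ by \eqref{eq:premise}. By \eqref{eq:shortcut}, the set
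$K'\cap V_\Gamma$ lies in one component of $\Gamma[R\setminus\Pi']$, so it has fewer than
$2^{i-1}$ vertices. The induction hypothesis and \eqref{eq:sound} yield
\[
K\subset Z'\cup M_{i-1}(Z')\subset S_j .
\]
As $K$ is a component of $G[S_j\setminus Z(\Pi)]$, it is also a component of
$G[(Z'\cup M_{i-1}(Z'))\setminus Z(\Pi)]$. This completes the induction.

For $i=\ell$ and $\Pi=\emptyset$ we obtain $U\subset M_\ell(F)$. Since
$R\cap S_j\subset F\cup U$, the claim follows.
\end{proof}

\subsection{Termination and running time}\label{sec:conv}

A \emph{round} consists of an upward sweep followed by a downward sweep.

\begin{lemma}\label{lem:rounds}
After $\lceil8q2^q\ln(qn)\rceil+1$ rounds, some constant vector is compatible.
\end{lemma}

\begin{proof}
Fix a vertex $v_0\in V_\Gamma$. For a vector $\hat x$, let $n_j^+$ and $n_j^-$ be the numbers of
components of $\Gamma[\{\hat x\ge\nu_j\}]$ and $\Gamma[\{\hat x<\nu_j\}]$, respectively, that do not
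contain $v_0$. Put $\pi(\hat x):=\sum_{j=1}^q(n_j^++n_j^-)$. If $\pi(\hat x)=0$, then $\hat x$ is
constant. At the start, $x^*|_{V_\Gamma}$ is compatible and has $\pi\le qn$. It suffices to show
that a compatible $\hat x$ with $\pi:=\pi(\hat x)>0$ can be replaced, after one round, by a
compatible vector with value at most $(1-1/(8q2^q))\,\pi$.

By the symmetry $x\mapsto-x$, we may assume $\max_jn_j^+\ge\pi/(2q)$. Choose $j$ to maximize
$2^jn_j^+$. With $n^+_{q+1}:=0$, we get
\[
n_{j+1}^+\le\tfrac12n_j^+,\qquad n_j^+\ge\frac{\pi}{2q2^q}.
\]
Consider the $n_j^+$ components of $\Gamma[\{\hat x\ge\nu_j\}]$ that avoid $v_0$. If $\hat x$ is not
equal to $\nu_j$ on such a component, it contains one of the components counted by $n^+_{j+1}$.
This happens for at most $n_j^+/2$ of them.

Next, contract all components of $\Gamma[\{\hat x\ge\nu_j\}]$ and of $\Gamma[\{\hat x<\nu_j\}]$. The
resulting simple bipartite graph has at most $\pi+1\le2\pi$ vertices and thus at most $2d\pi$
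edges. So at most $2d\pi/\kappa\le n_j^+/4$ of the components under consideration have degree
larger than $\kappa$. A component $R$ of degree at most $\kappa$ is simple, because every component
of $\Gamma-R$ contains one of its neighbors in the contracted graph. In total, there are at least
$n_j^+/4\ge\pi/(8q2^q)$ peaks at level $j$ that avoid $v_0$.

After the round, we lower $\hat x$ from $\nu_j$ to $\nu_{j-1}$ on all these peaks. Let $v$ be a
vertex of such a peak. If $x^*_v\ge\nu_j$, then $\lo_v\ge\nu_j$ by Lemma~\ref{lem:peak}. If
$x^*_v<\nu_j$, then $\hi_v\le\nu_{j-1}$ by compatibility. In both cases, $\nu_j$ and $\nu_{j-1}$ have
the same projection, so the new vector is compatible. Only the level $j$ has changed. The number
$n_j^+$ drops by the number of peaks. The number $n_j^-$ does not grow, since $\Gamma$ is connected
and each peak is therefore absorbed by an existing component of $\Gamma[\{\hat x<\nu_j\}]$.
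\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Instances with $n\le\mu$ are solved by enumeration. Otherwise, we compute $A$, $\Gamma$ and the
lists $\mathcal Y_D$, branch on the values on $A$, and run the number of rounds given in
Lemma~\ref{lem:rounds}. We discard every branch on which $\lo\le\hi$ fails.

At the end of each remaining branch and for each $\nu\in\W$, we define $x$ on $A\cup V_\Gamma$ by
projecting $\nu$ onto $[\lo_v,\hi_v]$. We extend $x$ by choosing one member of $\mathcal Y_D$ for
each pocket so that $J$ is minimal subject to $\beta(x)\le b$. The pockets are pairwise nonadjacent,
so this is done by dynamic programming over the $\exp(O(\Lambda))$ partial sums of $\beta$. We return
the best feasible point found, and report infeasibility if there is none. If \eqref{eq:P} is feasible,
Lemma~\ref{lem:rounds} and \eqref{eq:pocket} show that $x^*$ is among the points found.

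On every branch, $|\mathcal Z|\le(n^2+1)^{\ell p}=\exp(O(\log^3n))$ and therefore
$\log|\C_i|=O(\Lambda^3)$. By Theorem~\ref{thm:verdict}, each branching has at most
$\exp(O(\Lambda^8))$ children, and the same bound holds for its cost and its number of small
instances. A branch passes through $O(\log^2n)$ branchings. One call of the algorithm thus takes time
$\exp(O(\Lambda^{10}))$, apart from as many recursive calls.

Small instances have no minor $H$, have at most $n/2$ vertices, and use subsets of $\pm\W$ as value
sets. Their data are partial sums of terms from the original instance, so their encoding lengths stay
polynomial. The recursion has depth at most $\log_2n$, which gives the total bound
$\exp(O(\Lambda^{11}))$.
\end{proof}

\section{Consequences for control problems}\label{sec:control}

\subsection{Trust-region subproblems}\label{sec:2d}

With piecewise constant controls, the subproblem of \cite{LM,MSc} at an iterate $\bar x\in\W^V$ reads
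\begin{equation}\label{eq:TR}\tag{TR}
\min_{x\in\W^V}\ \sum_{v\in V}c_vx_v+\sum_{uv\in E}\alpha_{uv}|x_u-x_v|
\quad\text{such that}\quad\sum_{v\in V}\tau_v|x_v-\bar x_v|\le\Delta .
\end{equation}
Here, $\tau_v$ is the volume of the cell $v$. We assume that, after scaling, the $\tau_v$ are positive
integers bounded by a polynomial in $n$. The adjacency graph of a mesh of a planar domain is planar.
The meshes of any fixed surface also exclude a fixed minor.

\begin{corollary}\label{cor:TR}
On meshes with a fixed excluded minor, the following problems can be solved exactly in
quasi-polynomial time:
\begin{enumerate}
\item problem \eqref{eq:TR} for every fixed finite set $\W\subset\Z$,
\item problem \eqref{eq:TR} for equidistant sets $\W$ that are listed as part of the input,
\item the continuous-or-off subproblem of \cite[Section~4.4]{FW}, posed on such a mesh, with the number
of control components as part of the input and with its scalar minimum values given as rational numbers.
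\end{enumerate}
In particular, none of them is NP-hard unless every problem in NP has a quasi-polynomial algorithm.
\end{corollary}

\begin{proof}
Assertion (i) is Theorem~\ref{thm:main} with $\beta_v(z)=\tau_v|z-\bar x_v|$. For the other assertions,
note that we may take $H$ to be complete. Disjoint unions of copies of $G$ then have no minor $H$.

For (ii), we use \eqref{eq:levels} and treat the $q$ level sets as independent sets $T_1,\dots,T_q$. After
dividing the constraint by the common gap, this is a two-valued instance on $q$ disjoint copies of $G$.
Given its solution, let $x_v:=\nu_i$, where $i$ is the number of sets $T_j$ containing $v$. As the gaps are
equal and the slopes are nondecreasing, this increases neither the separable cost nor the constraint. By
the triangle inequality, it does not increase the total variation. Hence $x$ is optimal.

For (iii), once it is decided whether a component is on in a cell, its value solves a scalar convex
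problem that is independent of all other decisions, see \cite[Section~4.4]{FW}. What remains is a
two-valued instance with one copy of $G$ per component. Jumps at the boundary of the domain contribute
separable terms.
\end{proof}

Taking $\W=\{0,1\}$ and prescribing $\sum_vx_v$ also gives quasi-polynomial algorithms for minimum
bisection and for the densest subgraph of a given size on every proper minor-closed class. For the second
problem, recall that twice the number of edges inside a set equals its degree sum minus its cut size.

\subsection{Global minimizers for problems with few observations}

Since Theorem~\ref{thm:main} allows many constraints, it applies to the discretized control problem itself
whenever its smooth part depends on few linear observations of the control.

\begin{corollary}\label{cor:global}
Let $G$, $\W$ and $J$ be as in Theorem~\ref{thm:main}, and let $P\in\Q^{k\times V}$ have entries bounded by
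$\bar P$ in absolute value. Let $\Phi$ be a function on $P\W^V$ that can be evaluated and is Lipschitz
continuous with constant $L>0$ in the maximum norm. For $\varepsilon>0$, a global $\varepsilon$-minimizer of
$\Phi(Px)+J(x)$ over $\W^V$ can be computed with
\[
\exp\Bigl(O\bigl((k\log(2+n+nL\bar P/\varepsilon))^{11}\bigr)\Bigr)
\]
evaluations of $\Phi$ and operations, up to a polynomial factor in the input length.
\end{corollary}

\begin{proof}
Let $\bar\nu:=\max_j|\nu_j|$ and $\eta:=\varepsilon/(Ln\bar\nu)$. Let $\tilde P$ be the integer matrix obtained
by rounding the entries of $P/\eta$ to the nearest integers. For each integer vector $y$ in the box containing
$\tilde P\W^V$, minimize $J$ subject to $\tilde Px=y$ by Theorem~\ref{thm:main}. Return the best of these points.
If $x^\circ$ is a global minimizer, the point $x$ found for $y=\tilde Px^\circ$ satisfies $J(x)\le J(x^\circ)$ and
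$\|Px-Px^\circ\|_\infty\le n\eta\bar\nu=\varepsilon/L$.
\end{proof}

No convexity of $\Phi$ is needed, and the bound is uniform in the size of the regularization weights. It is
quasi-polynomial in $n$ and $1/\varepsilon$ if $k$ is polylogarithmic. An example is the identification of an
integer-valued initial state of the heat equation in a planar domain from its state at a fixed positive time.
By Weyl's law, $O(\log(1/\varepsilon))$ eigenmodes approximate the tracking term up to $\varepsilon$.

\subsection{Three space dimensions}

Three-dimensional grids do not exclude a minor, and here the subproblem is hard. The proof adapts the
construction of \cite{MSe}. The third dimension allows us to start from an arbitrary graph.

\begin{theorem}\label{thm:3d}
Problem \eqref{eq:TR} is strongly NP-hard on three-dimensional box grids, even for $\W=\{0,1\}$, $\bar x=0$ and
$\alpha_{uv}=\tau_v=1$.
\end{theorem}

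\begin{proof}
We identify $x$ with $S=\{x=1\}$. We may work on any induced subgraph of the grid. To this end, give all other
cells the cost $7$, so that no minimizer uses them, and subtract from each remaining $c_v$ the number of neighbors
of $v$ outside the subgraph.

Let $G_0$ be a graph with an even number $n_0$ of vertices, $e\ge1$ edges and bisection width $b_0\le e$. Computing
$b_0$ is NP-hard \cite{GJS}. Put $M:=e+1$ and $\sigma:=4Mn_0$. For the vertex $i$ of $G_0$, take the cube
$Q_i:=(2\sigma i,0,0)+\{1,\dots,\sigma\}^3$. If the $t$-th edge is $ii'$, join the top faces of $Q_i$ and $Q_{i'}$ by
an induced path in the plane $\{z_2=2t\}$ that runs horizontally at height $\sigma+2$. These paths are pairwise
nonadjacent and have at most $3en_0\sigma$ cells outside the cubes. Give the cube cells the cost $-M/\sigma^3$ and the
other path cells the cost $0$. Let $\Delta:=n_0\sigma^3/2+3en_0\sigma$. After multiplying the objective by $\sigma^3$,
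all data are polynomially bounded integers.

The cubes of one side of an optimal bisection, together with the paths between them, form a feasible set of value
$b_0-Mn_0/2$. We show that every feasible $S$ has value at least $b_0-Mn_0/2-1/2$, which proves the theorem. Let $I$
index the cubes that have more than half of their cells in $S$. Let $t_i$ be the number of cells of $Q_i$ outside $S$
if $i\in I$, and inside $S$ otherwise. Join each of these $t_i$ cells to each of the at least $\sigma^3/2$ other cells
of $Q_i$, changing one coordinate after the other. Every edge is used at most $\sigma^4/2$ times, so $S$ cuts at least
$t_i/\sigma$ edges inside $Q_i$.

If some $t_i\ge\sigma^2$, the value of $S$ is at least $\sigma-M\Delta/\sigma^3\ge\sigma-Mn_0/2-1/2$, which suffices.
Otherwise, $|S|\le\Delta$ implies $|I|\le n_0/2$, and the linear term is at least $-M|I|-Mn_0/\sigma\ge-M|I|-1/2$. Each
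slice $Q_i\cap\{z_2=2t\}$ has $\sigma^2>t_i$ cells. Hence, if the $t$-th edge of $G_0$ leaves $I$, then $S$ cuts an edge
in the plane $\{z_2=2t\}$. For $|I|=n_0/2$, at least $b_0$ edges are cut and the bound follows. For $|I|<n_0/2$, it
follows from $M>b_0$.
\end{proof}

\section{Outlook}

\subsubsection*{Running time}
Theorem~\ref{thm:main} is a complexity result. We have not optimized the exponent, and the algorithm is not meant for
computation in this form. The exchanges of Lemma~\ref{lem:exchange} involve only polylogarithmically many regions, and it
would be interesting to use them as dominance rules in a branch-and-bound solver.

\subsubsection*{Several activity intervals}
The outlook of \cite{FW} proposes controls with values in a union of several intervals. If the total variation acts on
the index of the interval, the subproblem has the form \eqref{eq:P}. Our result applies when the resulting cell costs are
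convex in this index. For three or more modes with nonconvex cell costs, estimate \eqref{eq:raise} fails, and we do not know
the complexity even on planar meshes.

\subsubsection*{Other discretizations}
We have treated the total variation of piecewise constant functions, as in \cite{FW,MSe}. The two-mesh discretization used in
\cite{BMMS} is not a sum over the edges of a graph and is not covered.

\appendix
\section{Proof of Theorem~\ref{thm:complete}}\label{sec:appendix}

For a partial labeling $\rho$, let $\mathcal S(\rho)$ be the family of sets $T\subset X\setminus\operatorname{dom}\rho$ such that
every extension of $\rho$ to $T\cup\operatorname{dom}\rho$ is admissible. Put $s(\rho):=|\mathcal S(\rho)|$. Each such $T$ has fewer
than $m$ elements, so $s(\rho)\le(N+1)^m$, and $s(\rho)$ can be computed in time $\exp(O(m\log N))$. If $\rho$ is admissible, then
$\emptyset\in\mathcal S(\rho)$ and $s(\rho)\ge1$.

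For $z\notin\operatorname{dom}\rho$, let $\rho_0$ and $\rho_1$ be the extensions of $\rho$ with the label $0$ and $1$ at $z$.
Restrictions of admissible labelings are admissible. Therefore, every $T\in\mathcal S(\rho_0)\cup\mathcal S(\rho_1)$ belongs to
$\mathcal S(\rho)$, and it does not contain $z$. If $T$ lies in both families, then $T\cup\{z\}\in\mathcal S(\rho)$ as well. This shows
\begin{equation}\label{eq:halve}
s(\rho)\ge s(\rho_0)+s(\rho_1).
\end{equation}
Define $h_\rho\colon X\to\{0,1\}$ to agree with $\rho$ on its domain. At every other point $z$, let $h_\rho(z)$ be a label $i$ for which
$s(\rho_i)$ is largest. The list consists of all $h_\rho$ with $|\operatorname{dom}\rho|\le m\log_2(N+1)$, and it can be computed within
the claimed time.

Let $\tau$ be admissible, and start with the empty labeling $\rho$. As long as $h_\rho(z)\ne\tau(z)$ for some
$z\in\operatorname{dom}\tau$, extend $\rho$ by the label $\tau(z)$ at $z$. By \eqref{eq:halve}, each step at least halves $s(\rho)$. On the
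other hand, $\rho$ remains a restriction of $\tau$, so $s(\rho)\ge1$. The process thus stops after at most $m\log_2(N+1)$ steps, with a
member $h_\rho$ of the list that extends $\tau$. \qed

\end{document}
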